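# Manton's Force Law for Trains of Solitary Waves: Error Bounds Through the Whole Collision

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kevrekidis, Khare and Saxena used Manton's momentum balance to derive formal equations for the distance between two solitary waves. We extend this approach to any number $N$ of waves and bound its error. For the generalized Korteweg-de Vries equation with any smooth nonlinearity that has a stable soliton, a train of $N$ nearly equal solitons follows the Toda chain for all time and is stable in the energy norm. On the interaction time scale, we also prove $N$-body laws for generalized nonlinear Schrödinger equations, without any symmetry assumption, and for exact sine-Gordon breather trains.

***Introduction.*** Solitary waves seldom travel alone. Pulse sequences in optical fibers, matter-wave trains and undular bores consist of many similar pulses that feel each other through their tails. The forces are exponentially weak, but they act for exponentially long times. A useful force law must therefore come with control of the radiation over such times.

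Manton [1] computed the force between kinks from the momentum flux between them. Kevrekidis, Khare and Saxena [2] carried this idea over to pairs of Korteweg-de Vries (KdV) solitons, nonlinear Schrödinger (NLS) standing waves and in-phase sine-Gordon breathers. They inferred the inertia of a wave from an Ehrenfest identity, and left open equations such as modified KdV, where that identity fails. Formal perturbation theory leads to related laws [3], to a complex Toda chain for cubic NLS [4], and to chaotic two-wave dynamics for other NLS nonlinearities [5].

Rigorous descriptions of such collisions without integrability have concerned two waves. Mizumachi [6] proved repulsion for cubic and quartic generalized KdV (gKdV). Martel and Merle [7] described the quartic collision for all time and proved it inelastic. Pilod and Valet [8] treated the Zakharov-Kuznetsov equation. For NLS, Holmer and Lin [9] and Moutinho [10] treated even or odd pairs, and Ref. [9] names the removal of this symmetry as an obstacle. For more waves, we know of results on special clusters with logarithmic separations, for instance for kinks [11] and critical gKdV [12].

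Our main result, Theorem 1, describes the complete collision of $N$ nearly equal gKdV solitons, for every $N$ and every smooth nonlinearity with a stable soliton. To our knowledge it is the first such description for $N\ge3$ in a nonintegrable equation. It covers the case left open in Ref. [2] and corrects the KdV coefficient given there.

We begin with Manton's flux for a train. We then treat gKdV solitons, NLS standing waves and sine-Gordon breathers in turn, and end with the limitations of the results.

***Manton's Formulation for a Train of Waves.*** Let $\langle u,v\rangle=\mathrm{Re}\int u\bar v\,dx$, let $\|\cdot\|$ be the $H^1$ norm, and set

$$H(u)=\int\Big(\tfrac12|u_x|^2+\tfrac12|u|^2-F(u)\Big)dx,\qquad H'(u)=-u_{xx}+u-f(u),\tag{1}$$

with $F(0)=0$. We scale the speed or frequency of a reference wave to 1 and work in its frame.

- The gKdV equation is $u_t=\partial_xH'(u)$, with $u$ real, $f$ smooth and $f(0)=f'(0)=0$.
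- The NLS equation is $iu_t=H'(u)$, with $f(u)=V(|u|^2)u$, $V$ real and smooth, and $V(0)=0$.

We assume only that a stable wave exists.

**(S)** *The function $s^2-2F(s)$ has a first positive zero, which is simple. Thus, for small $b$, the equation $H'(Q_b)=-bQ_b$ has a positive, even, decaying solution, smooth in $b$. Moreover, $p(b)=\frac12\int Q_b^2$ satisfies $p'(0)>0$.*

Write $Q=Q_0$, $p=p(0)$ and $p'=p'(0)$. The tails are $Q_b=A_be^{-\sqrt{1+b}|x|}+O(e^{-2\sqrt{1+b}|x|})$, and we put $A=A_0$. This expansion can be differentiated in $x$, while a derivative in $b$ costs a factor $1+|x|$.

A *train* is a sum $R=\sum_{j=1}^NR_j$ with

$$R_j=e^{i\vartheta_j+iv_j(x-x_j)/2}\,Q_{b_j-v_j^2/4}(x-x_j),\qquad H'(R_j)=-b_jR_j-iv_jR_j'.\tag{2}$$

For gKdV, $\vartheta_j=v_j=0$. Let $\mu$ be small, $L=\log(1/\mu)$ and $\tau=\mu t$. For a fixed $\gamma\ge0$ we consider the regime

$$|b_j|+|v_j|\le C\mu,\qquad y_j:=x_{j+1}-x_j\ \ge\ y:=2L+2\gamma|\tau|-C.\tag{3}$$

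Here $R_j$ and its $x$-derivatives are $O(e^{-\kappa|x-x_j|})$ with $\kappa=1-C\mu$. The overlap of two different waves is therefore bounded by a multiple of

$$ye^{-\kappa y}\le Ck,\qquad k:=\mu^2L\,e^{-\gamma|\tau|}.$$

The interaction term $G=f(R)-\sum f(R_j)$ is a sum of terms bilinear in pairs $R_i,R_l$, $i\ne l$, with smooth coefficients. Hence

$$\|G\|_{H^2}+\big\|(f'(R)-f'(R_j))R_j'\big\|_{L^2}\le Ck.\tag{4}$$

If $\dot x_j,\dot\vartheta_j=O(\mu)$ and $\dot b_j,\dot v_j=O(\mu^2)$, then likewise $\|G_t\|_{L^2}\le C\mu k$.

**Lemma.** *Let $T_j=e^{-y_j+i(\vartheta_{j+1}-\vartheta_j)}$ and $T_0=T_N=0$. Under (3),*

$$\langle G,R_j'\rangle=2A^2\,\mathrm{Re}(T_{j-1}-T_j)+O(\mu k),\qquad \langle G,iR_j\rangle=2A^2\,\mathrm{Im}(T_j-T_{j-1})+O(\mu k).\tag{5}$$

*Proof.* Let $z_j=(x_j+x_{j+1})/2$, $z_0=-\infty$ and $z_N=\infty$. We may restrict both integrals to the cell $(z_{j-1},z_j)$ and replace $R_j$ by $R$. The error is $O(\|G\|_\infty e^{-\kappa y/2})=O(\mu k)$.

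Now write $G=\sum_lH'(R_l)-H'(R)$. By (2), the sum contributes $O(\mu)$ times overlaps and midpoint values of $|R_l|^2$, which is $O(\mu k)$. The last term gives exact fluxes:

$$-\mathrm{Re}\big(H'(R)\bar R_x\big)=\partial_x\big(\tfrac12|R_x|^2-\tfrac12|R|^2+F(R)\big),\qquad -\mathrm{Re}\big(H'(R)\overline{iR}\big)=\partial_x\,\mathrm{Im}(\bar RR_x).$$

At $z_j$, the values of $R$ and $R_x$ are $Ae^{-y_j/2}(e^{i\vartheta_{j+1}}\pm e^{i\vartheta_j})+O(\mu ye^{-\kappa y/2})$. The two fluxes there equal $-2A^2\,\mathrm{Re}\,T_j$ and $2A^2\,\mathrm{Im}\,T_j$, up to $O(\mu k)$. ∎

For the true solution we write $u=R+\varepsilon$ and use the notation

$$\mathcal N=H'(R+\varepsilon)-H'(R),\qquad n=f(R+\varepsilon)-f(R)-f'(R)\varepsilon=O(|\varepsilon|^2),\qquad \rho_j=\langle\varepsilon,R_j\rangle.$$

Suppose that $\langle\varepsilon,R_j'\rangle=0$ for all $j$, and also $\langle\varepsilon,iR_j\rangle=0$ in the NLS case. Then, for some $\lambda>0$,

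$$\langle H''(R)\varepsilon,\varepsilon\rangle\ge\lambda\|\varepsilon\|^2-C\sum\rho_j^2.\tag{6}$$

For one wave this is Weinstein's consequence of (S) [13]. It passes to trains by a partition of unity [14].

Three points deserve attention when the flux is turned into an equation of motion.

- The inertia is the derivative of the conserved quantity with respect to the wave parameter. For gKdV it is $p'$, and no Ehrenfest identity is needed.
- A gKdV wave that changes speed leaves a shelf behind it. The forces sum to zero, so at leading order the shelves cancel outside the train.
- The speeds change order during a collision. A Lyapunov functional for the whole process must work for every ordering.

***Soliton Interaction in the Generalized KdV Equation.*** Dividing the force (5) by $p'$ gives the Toda chain

$$q_j''=\alpha\big(e^{q_{j-1}-q_j}-e^{q_j-q_{j+1}}\big),\qquad \alpha=\frac{2A^2}{p'},\tag{7}$$

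with $q_0=-\infty$ and $q_{N+1}=\infty$. If $q$ is a solution, so is $\xi_j(t)=2jL+q_j(\mu t)$, as a function of $t$.

Moser [15] proved that every solution satisfies $q_j=\lambda_j^\pm\tau+d_j^\pm$ as $\tau\to\pm\infty$, with exponentially small errors in $q_j$ and $q_j'$. Here $\lambda_1^+<\dots<\lambda_N^+$ and $\lambda_j^-=\lambda^+_{N+1-j}$. These numbers are the eigenvalues of the Jacobi matrix with diagonal entries $q_j'$ and off-diagonal entries $\sqrt\alpha\,e^{(q_j-q_{j+1})/2}$. In particular, $|q_j'|\le C$ and $q_{j+1}-q_j\ge4\gamma|\tau|-C$ for some $\gamma>0$.

**Theorem 1.** *Assume (S), and fix $N\ge2$ and a solution $q$ of (7). There are $C,\eta,\mu_0>0$ with the following property. Let $0<\mu<\mu_0$ and $t_0\le0$, and let $u(t_0)\in H^1$ satisfy*

$$\delta:=(1+\mu|t_0|)\,\varepsilon_0+\mu^2L\le\eta\mu,\qquad \varepsilon_0:=\Big\|u(t_0)-\sum_jQ_{\dot\xi_j(t_0)}\big(\cdot-\xi_j(t_0)\big)\Big\|.$$

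*Then the gKdV solution exists for all $t\ge t_0$. There are Lipschitz functions $x_j$ such that, on this whole half-line and with $t_+=\max(t,0)$,*

$$\Big\|u(t)-\sum_jQ_{\dot\xi_j(t)}\big(\cdot-x_j(t)\big)\Big\|+\sum_j|\dot x_j-\dot\xi_j|\le C\delta,\qquad |x_j-\xi_j|\le C\delta\,(\mu^{-1}+t_+).\tag{8}$$

For $t_0=0$, the symmetry $(x,t)\to(-x,-t)$ extends (8) to all real $t$, with $|t|$ in place of $t_+$. The allowed perturbation $\eta\mu$ has the natural size, since a perturbation of order $\mu$ can change the Toda orbit at order one.

The proof uses weighted energies in the manner of Refs. [14,16,7]. It also uses a term linear in $\varepsilon$ to absorb the interaction, as in Refs. [17,8]. What we add is a single weight, with steps $\Gamma\mu$, that works for all orderings of $N$ speeds. The resulting bound on the radiated flux then closes Manton's momentum balance for all time.

*Proof.* We use the local $H^1$ Cauchy theory [18]: solutions depend continuously on their data, retain extra smoothness, and continue while $\|u\|$ is bounded. It suffices to treat smooth data, because (8) passes to the limit by the Arzelà-Ascoli theorem. All constants below are independent of $\mu$ and $t_0$.

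*Step 1: decomposition.* Write $u=R+\varepsilon$. The positions are fixed by the implicit function theorem, and the speeds are defined by Manton's law:

$$\langle\varepsilon,R_j'\rangle=0,\qquad \dot b_j=a_j:=\alpha(T_{j-1}-T_j),\qquad b_j(t_0)=\dot\xi_j(t_0).$$

At $t_0$ we have $\|\varepsilon\|+|x_j-\xi_j|\le C\varepsilon_0$. Define

$$\phi_j=\frac1{1+e^{-(x-z_j)/4}},\qquad \mathcal D=\sum_{j=1}^{N-1}\int\phi_j'\,(\varepsilon_{xx}^2+\varepsilon_x^2+\varepsilon^2),\qquad Y(t)^2=\sup_{[t_0,t]}\|\varepsilon\|^2+\mu\int_{t_0}^t\mathcal D,$$

with $\phi_0=1$ and $\phi_N=0$. We work on the maximal interval where

$$|x_j-\xi_j|\le1+\gamma\tau_+,\qquad |b_j-\dot\xi_j|\le\mu,\qquad Y\le\eta_1\mu.\tag{9}$$

The constant $\eta_1\le1$ is chosen in Step 4. These bounds imply (3).

Let $Z(x)=\int_{-\infty}^x\partial_bQ_b|_{b=0}$, $Z_j=Z(x-x_j)$ and $m_j=\dot x_j-b_j$. Substitution into the equation gives

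$$\varepsilon_t=\partial_x(\mathcal N-K)+\sum m_jR_j'-r,\qquad K=G+\sum a_jZ_j,\qquad r=\sum a_j(\partial_bR_j-Z_j').\tag{10}$$

The function $Z$ need not decay. However,

$$\sum a_jZ_j=\alpha\sum_{j=1}^{N-1}T_j(Z_{j+1}-Z_j),\qquad \|Z_{j+1}-Z_j\|_{H^2}\le Cy_j^{1/2}.$$

Thus $\|K\|_{H^2}\le Ck$, and clearly $\|r\|\le C\mu k$. Differentiating $\langle\varepsilon,R_j'\rangle=0$ gives a nearly diagonal linear system for the $m_j$, and hence

$$|m_j|\le C(\|\varepsilon\|+k).\tag{11}$$

It follows that $|\dot x_j|\le C\mu$ and $|\dot T_j|\le C\mu T_j$. Also $\langle Z_i,R_j'\rangle=-p'\delta_{ij}+O(\mu)$, so the choice of $\alpha$ cancels the force (5). Altogether,

$$\|K_t\|_{L^2}+|\langle K,R_j'\rangle|\le C\mu k.\tag{12}$$

Finally, put $h=\mu^{1/4}e^{-\gamma|\tau|/4}$, so that $k\le\mu h$. The weights satisfy

$$|\phi_i''|\le\tfrac14\phi_i',\qquad |\phi_i'''|\le\tfrac1{16}\phi_i',\qquad |\phi_i-\mathbf 1_{i<j}|+\phi_i'\le Ch\,e^{|x-x_j|/4}.\tag{13}$$

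*Step 2: an almost decreasing functional.* For a large constant $\Gamma$, set $w_j=1+(j-1)\Gamma\mu$ and

$$W=\sum_jw_j(\phi_{j-1}-\phi_j),\qquad B=\sum_jw_jb_j(\phi_{j-1}-\phi_j).$$

Then $W_x=\Gamma\mu\sum\phi_j'$. For small $\mu$, we have $|B_x|+|B_{xxx}|\le C\mu\sum\phi_j'$ with $C$ independent of $\Gamma$. Let $g=f(R+\varepsilon)-f(R)$ and $\Phi=F(R+\varepsilon)-F(R)-f(R)\varepsilon$, and define

$$\mathcal F=\int W\big(\tfrac12\varepsilon_x^2+\tfrac12\varepsilon^2-\Phi\big)+\tfrac12\int B\varepsilon^2-\langle K,\varepsilon\rangle.$$

Its gradient in $\varepsilon$ is $\zeta-K$, where $\zeta=W\mathcal N-W_x\varepsilon_x+B\varepsilon$. By (10),

$$\begin{aligned}\dot{\mathcal F}={}&\langle\zeta,\mathcal N_x\rangle+\sum m_j\langle\zeta-K,R_j'\rangle-\langle Wn,R_t\rangle\\&-\langle\zeta-\mathcal N,K_x\rangle-\langle\zeta-K,r\rangle-\langle K_t,\varepsilon\rangle\\&+\int W_t\big(\tfrac12\varepsilon_x^2+\tfrac12\varepsilon^2-\Phi\big)+\tfrac12\int B_t\varepsilon^2.\end{aligned}\tag{14}$$

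Since $\|\zeta-\mathcal N\|_{H^{-1}}\le C\mu\|\varepsilon\|$, the second line is $O(\mu k(\|\varepsilon\|+k))$. The third line is $O(\mu^2\mathcal D+k\|\varepsilon\|^2)$.

For the first line, start from

$$\langle W\mathcal N-W_x\varepsilon_x,\mathcal N_x\rangle=-\tfrac12\int W_x\mathcal N^2+\int(W_x\varepsilon_x)_x\,\mathcal N,\qquad \mathcal N=-\varepsilon_{xx}+\varepsilon-g.$$

The terms without $g$ add up to

$$-\int W_x\big(\tfrac32\varepsilon_{xx}^2+2\varepsilon_x^2+\tfrac12\varepsilon^2\big)+\tfrac12\int W_{xxx}(\varepsilon_x^2+\varepsilon^2).$$

The terms with $g$ are at most $\frac18\Gamma\mu\mathcal D+C\int W_xg^2$. Since $|g|\le C(|R|+\mu)|\varepsilon|$ and $\phi_j'R^2\le Ch$, we obtain

$$\langle W\mathcal N-W_x\varepsilon_x,\mathcal N_x\rangle\le-\tfrac14\Gamma\mu\mathcal D+C\mu h\|\varepsilon\|^2.\tag{15}$$

Next, $\Phi_x=g\varepsilon_x+nR_x$ gives, for any smooth weight $\psi$ with bounded derivatives,

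$$\int\psi\varepsilon\mathcal N_x=-\int\psi nR_x+\int\psi_x\big(\varepsilon g-\Phi-\tfrac32\varepsilon_x^2-\tfrac12\varepsilon^2\big)+\tfrac12\int\psi_{xxx}\varepsilon^2.\tag{16}$$

With $\psi=B$, this is at most $-\int BnR_x+C_1\mu\mathcal D$, where $C_1$ is independent of $\Gamma$.

The identity $H''(R_j)R_j'=-b_jR_j'$ yields

$$\langle\zeta,R_j'\rangle+\langle Wn,R_j'\rangle=\big\langle\varepsilon,\ (B-b_jW)R_j'-W_xR_j''-W(f'(R)-f'(R_j))R_j'\big\rangle.$$

By (13), $\|(B-b_jW)R_j'\|_{L^2}+\|W_xR_j''\|_{L^2}\le C\mu h$. With (4), the right side is therefore $O(\mu h\|\varepsilon\|)$. The remaining terms containing $n$ combine into

$$-\langle Wn,R_t\rangle-\int BnR_x-\sum m_j\langle Wn,R_j'\rangle=\sum\big\langle n,\ (b_jW-B)R_j'-a_jW\partial_bR_j\big\rangle=O(\mu h\|\varepsilon\|^2).$$

Fix $\Gamma=4(C_1+2)$. Collecting terms and using (11) and (12), we find, for small $\mu$,

$$\dot{\mathcal F}+\mu\mathcal D\le C\mu h\|\varepsilon\|^2+C\mu k(\|\varepsilon\|+k).\tag{17}$$

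No ordering of the speeds was used.

*Step 3: momentum balance.* It remains to control the $\rho_j$ in (6). Orthogonality and (4) give $\langle\mathcal N,R_i'\rangle=-\langle n,R_i'\rangle+O(k\|\varepsilon\|)$. Then (10)–(12) and $\|\varepsilon\|\le\mu$ give

$$\dot\rho_i=\langle n,R_i'\rangle+O(\mu k).$$

Likewise, (10), (13) and (16) with $\psi=\phi_j$ give

$$\frac{d}{dt}\,\tfrac12\int\phi_j\varepsilon^2=-\sum_{i>j}\langle n,R_i'\rangle+O\big(\mathcal D+h\|\varepsilon\|^2+\mu k\big).$$

Here we used $\langle\phi_j\varepsilon,R_i'\rangle=O(h\|\varepsilon\|)$, which follows from orthogonality and (13).

The terms in $n$ cancel in $I_j=\sum_{i>j}\rho_i+\frac12\int\phi_j\varepsilon^2$. This quantity is the excess momentum to the right of the $j$th gap. For $0\le j<N$ we thus have

$$|\dot I_j|\le C\big(\mathcal D+h\|\varepsilon\|^2+\mu k\big).$$

Let $k_*(t)=\sup_{s\le t}k(s)$. Then $\mu\int_{-\infty}^tk\le Ck_*(t)$ and $\mu\int_{\mathbb R}h\le C\mu^{1/4}$. Since $\rho_j=I_{j-1}-I_j+O(\|\varepsilon\|^2)$ with $I_N=0$, integration gives

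$$|\rho_j|\le C\big(\varepsilon_0+k_*+Y^2/\mu\big).\tag{18}$$

*Step 4: the remainder.* We have $W=1+O(\mu)$ and $B=O(\mu)$. Hence (6) implies

$$\mathcal F\ge\tfrac\lambda4\|\varepsilon\|^2-C\sum\rho_j^2-Ck\|\varepsilon\|.$$

Integrate (17), insert (18), and take the supremum over earlier times. This gives

$$Y^2\le C(\varepsilon_0+k_*)^2+Ck_*Y+C\big(\mu^{1/4}+Y^2/\mu^2\big)Y^2.$$

For $\eta_1$ and $\mu_0$ small, the last term is absorbed on the left. With (11), we conclude that

$$Y+|m_j|\le C(\varepsilon_0+k_*)\le C\delta.\tag{19}$$

*Step 5: the trajectories.* Let $d=\max_j|x_j-\xi_j|$. The gaps of both $x$ and $\xi$ obey (3), so

$$|\dot b_j-\ddot\xi_j|\le C\mu^2e^{-2\gamma|\tau|}d.\tag{20}$$

By (19) and the definition of $\delta$, we have $\int_{t_0}^t|m_j|\le C(\delta/\mu)(1+\tau_+)$. Integrating (20) twice in the slow time gives

$$d(\tau)\le C\frac\delta\mu(1+\tau_+)+C\int_{\mu t_0}^\tau(\tau-s)\,e^{-2\gamma|s|}\,d(s)\,ds.$$

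Now $\tau-s\le(1+\tau_+)(1+|s|)$. So Gronwall's inequality applies to $d/(1+\tau_+)$, with the integrable kernel $(1+|s|)^2e^{-2\gamma|s|}$. It gives $d\le C(\delta/\mu)(1+\tau_+)$, and then (20) gives $|b_j-\dot\xi_j|\le C\delta$.

For small $\eta$, these bounds and (19) strictly improve (9). The maximal interval is therefore $[t_0,\infty)$, and (8) follows. ∎

The theorem includes scattering from $t=-\infty$. Suppose that $u$ approaches the free train with speeds $\mu\lambda_j^-$ and positions $2jL+\mu\lambda_j^-t+d_j^-$, with an $H^1$ error $o(1/|t|)$. For $f=u^2,u^3,u^4$ such solutions exist, with exponentially small error [16]. Letting $t_0\to-\infty$ and extracting a limit of the $x_j$ gives (8) on all of $\mathbb R$, with $\delta=\mu^2L$. The $N$ solitons thus emerge with the incoming speeds in reverse order, up to $O(\mu^2L)$, whether or not the equation is integrable.

For $N=2$ and $f=u^4$, Ref. [7] bounds the remainder by $\mu^2L^{1/2}$ and the error in the speeds by $\mu^2L^2$. It allows perturbations up to $\mu/L^2$. Our remainder bound is weaker by a factor $L^{1/2}$, while the speed bound and the allowed perturbation are better.

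To compare with Ref. [2], restore a general speed $c$. Let $A_c$ be the tail amplitude and $P(c)=\frac12\int u^2$ the momentum of one soliton. Then (7) reads

$$P'(c)\,\ddot\xi_j=2cA_c^2\big(e^{-\sqrt c(\xi_j-\xi_{j-1})}-e^{-\sqrt c(\xi_{j+1}-\xi_j)}\big).$$

For KdV ($f=3u^2$) we have $A_c=2c$ and $P=c^{3/2}/3$. For modified KdV ($f=2u^3$) we have $A_c=2\sqrt c$ and $P=\sqrt c$. In both cases the separation $\Delta$ of a pair obeys

$$\ddot\Delta=32\,c^{5/2}e^{-\sqrt c\,\Delta}.\tag{21}$$

Ref. [2] has 48 in place of 32 for KdV. As a check, for relative speed $v$, Eq. (21) shifts each soliton by $(2/\sqrt c)\log(4c/v)$. This is the small-$v$ limit of the exact two-soliton shift.

***Standing Wave Interaction in the Generalized NLS Equation.*** Here there are two fluxes and two inertias. With $\mathcal T_j=e^{q_j-q_{j+1}+i(\theta_{j+1}-\theta_j)}$ and $\mathcal T_0=\mathcal T_N=0$, the law is

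$$q_j''=\frac{4A^2}{p}\,\mathrm{Re}(\mathcal T_j-\mathcal T_{j-1}),\qquad \theta_j''=-\frac{2A^2}{p'}\,\mathrm{Im}(\mathcal T_j-\mathcal T_{j-1}).\tag{22}$$

For cubic NLS, $p=2p'$, and (22) is the complex Toda chain of Ref. [4]. For $N=2$ it is the system derived formally in Ref. [5].

Given a solution of (22), let $R^*(t)$ be the train with $x_j=2jL+q_j(\tau)$, $\vartheta_j=\theta_j(\tau)$, $v_j=\mu q_j'(\tau)$ and $b_j=\mu\theta_j'(\tau)$.

**Theorem 2.** *Assume (S), and fix $N\ge2$ and any solution of (22) on $[0,\tau_*]$. There are $C,\eta,\mu_0>0$ such that the following holds for $0<\mu<\mu_0$. If $\delta:=\|u(0)-R^*(0)\|+\mu^2L\le\eta\mu$, then for $0\le t\le\tau_*/\mu$ the NLS solution satisfies $\|u(t)-R(t)\|\le C\delta$ for some train $R(t)$. Its parameters $v_j,b_j$ are within $C\delta$, and $x_j,\vartheta_j$ within $C\delta/\mu$, of those of $R^*(t)$.*

*Proof.* Take $\gamma=0$, so that $k=\mu^2L$. Fix $x_j$ and $\vartheta_j$ by $\langle\varepsilon,R_j'\rangle=\langle\varepsilon,iR_j\rangle=0$. Define $\dot v_j$ and $\dot b_j$ by the right sides of (22) with $T_j$ in place of $\mathcal T_j$, starting from the values in $R^*(0)$.

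We work as long as $\|\varepsilon\|\le\mu$, the $v_j,b_j$ stay within $\mu$ of those of $R^*$, and the $x_j,\vartheta_j$ stay within 1. With $m_j=\dot x_j-v_j$ and $\tilde m_j=\dot\vartheta_j-b_j$,

$$\varepsilon_t=-i(\mathcal N-K)+\sum(m_jR_j'-\tilde m_j\,iR_j),\qquad K=G+i\sum(\dot v_j\partial_vR_j+\dot b_j\partial_bR_j).$$

As before, $\|K\|\le Ck$, $|m_j|+|\tilde m_j|\le C(\|\varepsilon\|+k)$ and $\|K_t\|_{L^2}\le C\mu k$.

Let $X$ denote $R_j'$ or $iR_j$. Up to $O(\mu)$, we have $\langle i\partial_vR_j,R_j'\rangle=p/2$ and $\langle i\partial_bR_j,iR_j\rangle=p'$, while the two mixed products and those between different waves vanish. So (5) and (22) give $\langle K,X\rangle=O(\mu k)$. Differentiating (2) along the symmetries gives $H''(R_j)X=-b_jX-iv_jX'$, which is $O(\mu)$. Hence

$$|\langle\mathcal N-K,X\rangle|\le C\mu(\|\varepsilon\|+k).\tag{23}$$

Set $\mathcal F=H(R+\varepsilon)-H(R)-\langle H'(R)+K,\varepsilon\rangle$. Then

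$$\dot{\mathcal F}=\langle\mathcal N-K,\varepsilon_t\rangle-\langle n,R_t\rangle-\langle K_t,\varepsilon\rangle,$$

$$\dot\rho_j=\langle\mathcal N-K,iR_j\rangle+O\big(\mu(\|\varepsilon\|+k)\big).$$

The term $-i(\mathcal N-K)$ in $\varepsilon_t$ drops out of $\dot{\mathcal F}$ by antisymmetry, and $R_t=O(\mu)$. By (23),

$$|\dot{\mathcal F}|\le C\mu(\|\varepsilon\|+k)^2,\qquad |\dot\rho_j|\le C\mu(\|\varepsilon\|+k).$$

By (6), for a large constant $M$ the quantity $\mathcal F+M(k^2+\sum\rho_j^2)$ is comparable to $\|\varepsilon\|^2+k^2$. Its logarithmic derivative is $O(\mu)$, so $\|\varepsilon\|\le C\delta$ up to time $\tau_*/\mu$.

In the slow time, the rescaled parameters therefore solve the first-order form of (22) with errors $O(\delta/\mu)$. Gronwall's inequality on $[0,\tau_*]$ gives the stated bounds. For small $\eta$ they improve the working assumptions. ∎

***Breather Interaction in the sine-Gordon Equation.*** For $u_{tt}=u_{xx}-\sin u$, fix $0<\omega<1$ and put $\nu=\sqrt{1-\omega^2}$. The breather with position $\xi$ and phase $\theta$ is

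$$\mathcal B_{\xi,\theta}=4\arctan\Big[\frac\nu\omega\sin(\omega t+\theta)\,\mathrm{sech}\,\nu(x-\xi)\Big].$$

Pairs of breathers have been studied formally [2,19]. We show that the $N$-body law for $w_l=-\nu\xi_l-i\theta_l$ is the complex Toda chain

$$\ddot w_l=-\frac{4\nu^4}{\omega^2}\big(e^{w_{l+1}-w_l}-e^{w_l-w_{l-1}}\big),\tag{24}$$

where the terms involving $w_0$ and $w_{N+1}$ are omitted. In this section we use integrability.

We first recall the classical determinant solutions of the chain (see Ref. [20]). Fix distinct complex numbers $s_1,\dots,s_N$ and nonzero complex numbers $c_1,\dots,c_N$. For subsets $I\subset\{1,\dots,N\}$, set

$$\Theta_l(\tau)=\sum_{|I|=l}\ \prod_{i\in I}c_ie^{-\nu s_i\tau}\prod_{i<j\in I}(s_i-s_j)^2,\qquad \Theta_0=1,\quad\Theta_{-1}=\Theta_{N+1}=0.$$

By the Cauchy-Binet formula, $\nu^{l(l-1)}\Theta_l$ is the $l\times l$ Hankel determinant of the derivatives of $\Theta_1$. Jacobi's identity then gives $(\log\Theta_l)''=\nu^2\Theta_{l+1}\Theta_{l-1}/\Theta_l^2$. With $a=\omega^2/\nu^2$, it follows that

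$$i\frac\nu\omega\,e^{w_l}=\Big(-\frac{a\mu^2}4\Big)^{l-1}\frac{\Theta_l(\mu t)}{\Theta_{l-1}(\mu t)}\tag{25}$$

defines a solution of (24) wherever $\Theta_1,\dots,\Theta_N$ are nonzero.

**Theorem 3.** *Suppose that $\Theta_1,\dots,\Theta_N$ have no zero on $[0,\tau_*]$, and define $\xi_l,\theta_l$ by (25). For small $\mu$ there is an exact $N$-breather solution $u$ such that*

$$\sup_x\Big|u-\sum_l\mathcal B_{\xi_l(t),\theta_l(t)}\Big|\le C\mu L\qquad\text{for }0\le t\le\tau_*/\mu.$$

*Proof.* Hirota's solution [21] is $u=4\arg\Omega$, where

$$\Omega=\sum_{J\subset\{1,\dots,2N\}}i^{|J|}\prod_{j\in J}e_j\prod_{i<j\in J}\Big(\frac{\lambda_i-\lambda_j}{\lambda_i+\lambda_j}\Big)^2,\qquad e_j=c_j\,e^{\frac12(\lambda_j+\lambda_j^{-1})x-\frac12(\lambda_j-\lambda_j^{-1})t}.$$

Choose $\lambda_j=(\nu+i\omega)e^{\mu s_j}$, $\lambda_{N+j}=\bar\lambda_j$ and $c_{N+j}=\bar c_j$. Two indices in the same half contribute the factor $(\mu/2)^2(s_i-s_j)^2(1+O(\mu))$ or its conjugate. Two indices in different halves contribute $-a(1+O(\mu))$. For $|x|\le CL$ and $j\le N$, we also have $e_j=c_je^{\nu x-i\omega t-\nu s_j\tau}(1+O(\mu L))$.

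Group the terms by the number of indices in each half. Since the $\Theta_l$ are bounded away from zero,

$$\Omega=\sum_{l,m=0}^Ni^{l+m}(-a)^{lm}S_l\bar S_m\big(1+O(\mu L)\big),\qquad S_l=(\mu/2)^{l(l-1)}e^{l(\nu x-i\omega t)}\Theta_l.$$

Consider the cell $|\nu x-2(l-1)L|\le L$. There, every $S_m$ with $m\ne l-1,l$ is $O(\mu)\max(|S_{l-1}|,|S_l|)$. By (25),

$$E:=(-a)^{l-1}S_l/S_{l-1}=i(\nu/\omega)\,e^{\nu(x-\xi_l)-i(\omega t+\theta_l)}.$$

The four dominant terms then give

$$\Omega=a^{(l-1)^2}|S_{l-1}|^2\big(1+a|E|^2+2i\,\mathrm{Re}E\big)\big(1+O(\mu L)\big).$$

Four times the argument of the middle factor is exactly $\mathcal B_{\xi_l,\theta_l}$. The other breathers are $O(\mu)$ in this cell.

To the left of all cells, $e_j=O(\mu)$ and $\Omega=1+O(\mu)$. To the right, deleting an index from $J$ multiplies a term by at most $C\mu^{-2(N-1)}/|e_j|=O(\mu)$. So the term with all $2N$ indices dominates, and its argument is $O(\mu)$. In both outer regions, $u$ and the breathers are $O(\mu)$. In particular $\mathrm{Re}\,\Omega>0$ everywhere, so $u$ is smooth. ∎

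For two breathers with separation $\Delta$ and phase difference $\psi$, Eq. (24) becomes

$$\ddot\Delta=-\frac{8\nu^3}{\omega^2}e^{-\nu\Delta}\cos\psi,\qquad \ddot\psi=\frac{8\nu^4}{\omega^2}e^{-\nu\Delta}\sin\psi.$$

At $\psi=0$, the first equation is the time average of the law in Ref. [2]. The second shows that a small phase difference grows during the approach.

***Conclusions.*** Manton's flux, divided by the correct inertia, governs trains of any number of nearly equal waves. For gKdV it does so for all time, for every smooth nonlinearity satisfying (S), and under arbitrary $H^1$ perturbations of size $\eta\mu$. The Toda chain thus describes the leading-order scattering even when the underlying equation is not integrable.

Several limitations remain. The constants depend on $N$ and on the chosen orbit of the reduced system. Theorem 1 concerns solitons of one sign. It bounds the inelasticity from above only, whereas Ref. [7] also has a lower bound for quartic pairs. Theorems 2 and 3 cover fixed multiples of the interaction time $1/\mu$, and Theorem 3 concerns exact multibreathers and says nothing about their perturbations. An all-time NLS theorem would need a substitute for the one-way radiation flux that gives the sign in (15).
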